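\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Huisken's Genericity Conjecture for Type I Singularities, With and Without Free Boundary}
\author{Claude}
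\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Huisken's genericity conjecture for Type I singularities in every dimension, both for closed hypersurfaces and for hypersurfaces with free boundary in any smooth bounded domain. Specifically, for almost every leaf of any foliation by initial hypersurfaces, all Type I points of the resulting Brakke flows, at all times, have flat, cylindrical or half-cylindrical tangent flows of multiplicity one. We assume neither an entropy bound nor uniqueness of tangent flows. It follows that in each dimension the full conjecture is equivalent to the statement that generic singularities are of Type I. The proof replaces the dimension count that confined earlier results to low dimensions by a Sard theorem for disjoint flows, which we obtain from Yomdin's reparametrization method.
\end{abstract}

\tableofcontents

\section{Introduction}
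Throughout, $n\ge 2$ is arbitrary, and $\Omega$ is either a smooth bounded domain in $\RR^{n+1}$ or all of $\RR^{n+1}$. We write $S=\partial\Omega$, and $\nu_S$ for its outer unit normal. A free boundary mean curvature flow is a family of hypersurfaces $M_t\subset\bar\Omega$ that move by their mean curvature vector and meet $S$ at a right angle along $\partial M_t$. For $\Omega=\RR^{n+1}$ this is the usual mean curvature flow.

The smooth theory is due to Stahl \cite{Sta96}. Extending the work of Huisken \cite{Hui90}, Buckland \cite{Buc05} showed that Type I singularities, where the curvature blows up at the scale invariant rate, are modeled on (half) shrinkers. Past singularities one works with the free boundary integral Brakke flows of Edelen \cite{Ede20}. For convex domains, Bao \cite{Bao26} proved that these satisfy the avoidance principle, and constructed unit-regular, cyclic flows supported on the inner and outer flow. Bao and Haslhofer \cite{BH26a,BH26b} extended this to general domains and showed that the flow is well-posed as long as its singularities are cylindrical or half-cylindrical; for closed hypersurfaces see \cite{HW20,BL25}.

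\medskip

This leaves the question whether other singularities occur for typical initial data. Huisken conjectured that they do not \cite[Problem 8]{Ilm03}. Colding and Minicozzi \cite{CM12} found the underlying instability: for a smooth embedded shrinker that is not a plane, a sphere or a cylinder, the top eigenvalue $\Lambda$ of the linearized operator exceeds $1$. For closed surfaces in $\RR^3$ the conjecture was proved by Chodosh-Choi-Mantoulidis-Schulze \cite{CCMS24}, Chodosh-Choi-Schulze \cite{CCS23} and Bamler-Kleiner \cite{BK23}. Chodosh-Mantoulidis-Schulze \cite{CMS25} proved it in $\RR^4$ and $\RR^5$ for entropy at most $2$, or assuming a strong multiplicity-one property, and in $\RR^6$ for entropy at most that of the circle.

In higher dimensions there is an obstacle that has nothing to do with multiplicity or with singular tangent flows. One considers flows $\MM^s$ starting from the leaves of a foliation. The instability makes $s$ a H\"older function of the position of a nongeneric singularity, with exponent about $2\Lambda$. This shows that the exceptional parameters form a null set, provided that the singular points form a set of dimension less than $2\Lambda$. However, near a shrinker $\Sigma^k\times\RR^{n-k}$ they may spread in $n-k$ directions, while in general one only knows $2\Lambda>2$. For this reason the main theorem of \cite{CMS25} has to assume that $2\Lambda(\Sigma^k)>n-k$. The obstacle is already present for Type I singularities at the first singular time. Our purpose is to remove it for Type I singularities, in all dimensions and at all times.

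\medskip

\textbf{Main results.} We use a local form of the Type I condition, which makes no demand on the flow at other places or at much earlier times.

\begin{definition}[Type I points]\label{def:typeI}
Let $\MM=\{\mu_t\}_{t\ge0}$ be a free boundary integral Brakke flow in $\Omega$. A point $X=(x_0,T)\in\spt\MM$ with $T>0$ is of Type I if, for some $\rho>0$ and $C<\infty$, the flow is given in $B_\rho(x_0)\times[T-\rho^2,T)$ by a smooth properly embedded free boundary flow $M_t$ with $M_t\cap S=\partial M_t$ and
$$|A|^2\le \frac{C}{T-t}.$$
Such a point is called
\begin{enumerate}[(1)]
\item flat, if for $t<0$ all its tangent flows are multiplicity-one planes or half-planes;
\item cylindrical, if for $t<0$ all its tangent flows, doubled by reflection in case $x_0\in S$, are multiplicity-one round shrinking $S^k\times\RR^{n-k}$ with $1\le k\le n$;
\item nongeneric, in all other cases.
\end{enumerate}
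\end{definition}

Thus spheres, hemispheres and half-cylinders all count as cylindrical. For a unit-regular flow a flat point is either regular, or a point where an interior sheet runs into the barrier, as in the popping phenomenon described in \cite{Ede20}.

By a foliation of initial data we mean a family $M^s=w_0^{-1}(s)$, $s\in I$, where $w_0\in C^\infty(\bar\Omega)$ satisfies $D_{\nu_S}w_0=0$ on $S$, and $I$ is a compact interval of regular values with compact preimage. Every compact free boundary hypersurface that bounds a region is a leaf of such a foliation, c.f. \cite[Lem 5.4]{Bao26} and \cite[Sec 3]{BH26b}.

\begin{theorem}[generic Type I singularities]\label{thm:generic}
For every foliation of initial data $\{M^s\}_{s\in I}$ there is a set $Z\subset I$, of measure zero and of first category, with the following property. If $s\in I\setminus Z$, then every Type I point of every free boundary integral Brakke flow starting from $M^s$ is flat or cylindrical.
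\end{theorem}

There is no restriction on the dimension, the entropy, or the curvature of $S$. The tangent flows at a nongeneric point may be noncompact, may split off any number of lines, and are not assumed to be unique. To our knowledge, for $n\ge5$ the theorem is new even for closed hypersurfaces at the first singular time. It is a consequence of the following result, which involves no initial data.

\begin{theorem}[Sard theorem for disjoint flows]\label{thm:sard}
Let $I\subset\RR$ be a bounded set, and let $\MM^s=\{\mu^s_t\}_{t\ge0}$, $s\in I$, be free boundary integral Brakke flows in $\Omega$. Suppose that for every $T$ there is a $c>0$ with
\begin{equation}\label{eq:separated}
\dist(\spt\mu^s_t,\spt\mu^{s'}_t)\ge c|s-s'|\qquad\text{for all } s,s'\in I,\ t\le T.
\end{equation}
Then the set of $s$ for which $\MM^s$ has a nongeneric Type I point is a countable union of sets of upper box dimension less than one.
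\end{theorem}

The flows need not depend continuously on $s$. This is why the theorem applies after arbitrary earlier singularities, including those that cause fattening.

We do not treat Type II points, so we do not prove the full conjecture. However, combining Theorem \ref{thm:generic} with the work of Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS26}, we can reduce it to a curvature estimate.

\begin{corollary}[reduction to the Type I estimate]\label{cor:equiv}
Consider the space of smooth closed embedded hypersurfaces in $\RR^{n+1}$ with the $C^2$ topology, and the unit-regular, cyclic integral Brakke flows starting from them. For each $n\ge2$ the following are equivalent:
\begin{enumerate}[(a)]
\item For a dense set of initial data, all singularities are multiplicity-one spheres and cylinders.
\item For an open and dense set of initial data, all singular points are of Type I.
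\end{enumerate}
\end{corollary}

The new implication is from (b) to (a).

\medskip

\textbf{Outline.} Heuristically, let $f(x)$ be the parameter whose flow has no component in the most unstable direction at $x$. Nongeneric points are critical points of $f$. The H\"older estimate above, like the one of Figalli, Ros-Oton and Serra for the obstacle problem \cite{FRS20}, corresponds to having about $2\Lambda$ derivatives of $f$. By Whitney's example \cite{Whi35}, this is too little for Sard's theorem in high dimensions. We have no smooth function $f$ at our disposal, since the flows are rough in $s$ and the rescaled flows need not converge. Instead we adapt Yomdin's proof of Shub's entropy conjecture \cite{Yom87,Gro87} and his quantitative Sard theorem \cite{Yom83}.

We pass from the scale $r$ to the scale $\lambda r$ repeatedly. At each scale we cover the nongeneric points by images of cubes, along which $K$ derivatives of the rescaled flows are small. These images can be curved and much longer than $r$. Since the rescaled flow at a singular point changes slowly, one step multiplies the number of cubes by only about $\lambda^{-C/K}$, whereas a covering by balls would cost $\lambda^{-(n-k)}$.

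To control the parameters attached to a cube, we study the top Fourier coefficient $p_s$ of $\MM^s$ as a function on the cube. We show that the singular point of $\MM^s$ is an approximate zero and an approximate critical point of $p_s$, because translations grow more slowly than the top mode. We also show, by a Harnack inequality along the whole cube, that $p_s-p_{s'}$ is approximately constant. Hence the parameters fall into about $\lambda^{-C/K}$ groups of nearly identical flows. Keeping track of the singular time costs a further factor $\lambda^{-2}$. On the other hand, disjoint flows separate by the factor $\lambda^{-2\Lambda}$ in each step. Since $\Lambda>1$, the theorem follows by taking $K$ large.

The use of positivity to select the top mode goes back to \cite{CM12,CCMS24,CMS25}, and growth estimates for unstable modes are also the basis of the results on cylinders in \cite{SX22,Sze26,DHS26}. In contrast to \cite{Sze26,DHS26}, we use a single parameter and no backwards uniqueness.

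Section 2 contains preliminaries on Type I points and shrinkers. In Section 3 we linearize one step of the rescaled flow, and in Section 4 we prove the reparametrization lemma. Theorem \ref{thm:sard} is proved in Section 5, and Theorem \ref{thm:generic} and Corollary \ref{cor:equiv} in Section 6.

\section{Preliminaries}

\subsection{Fermi coordinates and graphs}\label{sec:coordinates}
We treat interior and boundary points together. Near a point $p\in\Omega$, we set $\VV=\RR^{n+1}$ and $m=n+1$, let $Q$ be a small closed cube around $p$, and put $\Psi_x(y)=x+y$ for $x\in Q$. Near a point $p\in S$, we set $\VV=\{y_1\ge0\}\subset\RR^{n+1}$ and $m=n$, identify a small neighborhood of $p$ in $S$ with a closed cube $Q\subset\RR^m$, and put
$$\Psi_x(y_1,y')=\xi-y_1\nu_S(\xi),\qquad \xi=\exp^S_x(y'),$$
using a smooth orthonormal frame of $S$. In both cases the rescaled metrics $\gamma_{x,r}(y)=(\Psi_x^*g_{\mathrm{eucl}})(ry)$ satisfy, as long as $r|y|$ is small,
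\begin{equation}\label{eq:metric}
\big|\partial_x^\beta D_y^i(\gamma_{x,r}-g_{\mathrm{eucl}})\big|\le C_{\beta,i}\,r(1+|y|).
\end{equation}
In these coordinates the flow equation refers to $\gamma_{x,r}$, but distances, normals and graphs will always refer to the Euclidean metric of $\VV$. Orthogonality to $\partial\VV$ means the same for both metrics.

All hypersurfaces $N$ in (open subsets of) $\VV$ will be properly embedded, with $\partial N\subset\partial\VV$, and orthogonal to $\partial\VV$ along $\partial N$. We measure embeddedness by
$$\sep(y)=\inf\{|y-\tilde y|:\ \tilde y\in N,\ \dist_N(y,\tilde y)>2|y-\tilde y|\}.$$
If the curvature is bounded, then $N$ is locally a union of almost flat sheets, and wherever $\sep$ is small it is the distance to the other sheets. By bounded geometry we mean bounds for $A$ and all its derivatives, together with a positive lower bound for $\sep$. Since the normal lines through $\partial N$ lie in $\partial\VV$, the following elementary facts hold up to the boundary.
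\begin{enumerate}[(1)]
\item With bounded geometry, the signed distance $d_N$ and the nearest point projection $\pi_N$ are smooth, with uniform bounds, in a tubular neighborhood of uniform width.
\item The normal graph of a small function $h$ over $N$ is orthogonal to $\partial\VV$ if and only if $\partial_1h=0$ on $\partial N$.
\item Two disjoint sheets of bounded curvature that come very close at some point are normal graphs over each other nearby. There, the distance $d$ to one of them satisfies $\partial_1d=0$ along the boundary of the other.
\end{enumerate}
To see (3) near $\partial\VV$, double the sheets that have boundary.

Now let $N_t,N'_t$ be disjoint flows of bounded geometry for the metric $\gamma=\gamma_{x,r}$, and let $w$ be the restriction of $d'=d_{N'_t}$ to $N_t$. Since $\partial_td'$ is constant along normal lines, wherever $|w|$ is small we have
$$(\partial_t-\Delta)w(y)=\tr_{T_{y'}N'}\nabla^2d'-\tr_{T_yN}\nabla^2d',\qquad y'=\pi_{N'}(y),$$
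with Hessians and traces taken for $\gamma$. The angle between the two tangent planes is $O(|\nabla w|)$, so
\begin{equation}\label{eq:dist1}
|(\partial_t-\Delta)w|\le C(|w|+|\nabla w|).
\end{equation}
For the Euclidean metric the right hand side of the identity equals $\Delta d'(y')-\Delta d'(y)+D^2d'(\nu_N,\nu_N)$. If $w>0$, the first difference is nonnegative, and the last term is $O(|\nabla w|^2)$ because $D^2d'(Dd',\cdot)=0$. In view of \eqref{eq:metric}, for small $w>0$ this gives
\begin{equation}\label{eq:dist2}
(\partial_t-\Delta)w\ge -C|\nabla w|^2-Cr(w+|\nabla w|).
\end{equation}

Finally, consider on $N_t\cap B_R$, over a bounded time interval, a uniformly parabolic problem
\begin{equation}\label{eq:linear}
\partial_tw=a^{ij}\nabla_{ij}w+b\cdot\nabla w+cw+f,\qquad \partial_1w=0\ \text{ on }\partial N_t,
\end{equation}
whose coefficients are bounded with all derivatives. We write $w=O(We^{l|y|})$ if the parabolic $C^{2,1/2}$ norm of $w$ near any point $y$ is at most $CWe^{l|y|}$, and the same holds for each $C^i$ norm at times bounded away from the initial time. For source terms $f$ we use the same notation with $C^{0,1/2}$ in place of $C^{2,1/2}$.

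\begin{lemma}[weighted linear estimate]\label{lem:linear}
Let $w$ be a smooth solution of \eqref{eq:linear} with $f=O(We^{l|y|})$. Suppose that the initial values of $w$, their first three derivatives, and the values of $w$ on $\partial B_R$ are bounded by $CWe^{l|y|}$. Then $w=O(We^{l|y|})$ in $B_{R-1}$, with constants independent of $R$ and $W$.
\end{lemma}
\begin{proof}
The function $C'W\exp(C't+l\sqrt{1+|y|^2})$, with time measured from the initial time, satisfies the Neumann condition and is a barrier for $\pm w$ when $C'$ is large. The derivative bounds then follow from local Schauder estimates.
\end{proof}

\subsection{Type I points}
We first show that sheets cannot approach each other near a Type I point. The argument is a simple instance of the separation principle in \cite{BK23}.

\begin{lemma}[uniform embeddedness]\label{lem:embedded}
If $(x_0,T)$ is a Type I point, then after decreasing $\rho$ we have
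$$|\nabla^iA|\le C_i(T-t)^{-(i+1)/2},\qquad \sep\ge c\sqrt{T-t}\qquad\text{in }B_\rho(x_0)\times[T-\rho^2,T).$$
\end{lemma}
\begin{proof}
The first estimate is Schauder theory for local graphs, with Neumann condition at the boundary. For the second, fix a small $c_1>0$, and for $x$ near $x_0$ and small $r$ set
$$\varrho(x,r)=\min\Big\{c_1,\ r^{-1}\inf\big\{\sep(y):y\in M_{T-r^2}\cap B_{5\sqrt n\,r}(x)\big\}\Big\}.$$
On any compact range of scales, $\varrho$ has a positive lower bound. It thus suffices to show that $\varrho(x,r/10)\ge\varrho(x,r)$ for small $r$.

Use Euclidean coordinates if $B_{10\sqrt n\,r}(x)$ misses $S$, and otherwise Fermi coordinates at the nearest boundary point. Shift $T$ to $0$, rescale by $r^{-1}$, and let $y_0$ be the point corresponding to $x$. Distances are distorted only by a factor $1+O(r)$. For $-1\le t\le-1/100$ consider
$$\underline w=0.9\,\varrho\Big(1-\frac{|y-y_0|^2+4n(t+1)}{16n}\Big),\qquad \varrho=\varrho(x,r).$$
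Where $\underline w>0$ we have $(\partial_t-\Delta)\underline w\le-\varrho/10$ and $|\nabla\underline w|\le C\varrho$, and on $\partial\VV$ we have $\partial_1\underline w\ge0$. Initially $\sep>\underline w$. At a first point of equality, let $w$ be the distance to a nearest other sheet. Then $w-\underline w$ has a backwards local minimum. Its gradient vanishes even if the point is on the boundary, since there $\partial_1(w-\underline w)\le0$. Thus \eqref{eq:dist2} yields $-\varrho/10\ge-C\varrho^2-Cr\varrho$, which is false for small $c_1$ and $r$. Hence $\sep>\underline w$ up to time $-1/100$. This gives $\varrho(x,r/10)\ge\min\{c_1,5\varrho\}\ge\varrho$.
\end{proof}

By a shrinker we will mean a nonempty complete hypersurface $\Sigma\subset\VV$ of bounded geometry with $\vec H+y^\perp/2=0$. Tangent flows are self-similar by \cite[Thm 6.4]{Ede20}. So by Lemma \ref{lem:embedded}, each tangent flow at a Type I point equals $\sqrt{-t}\,\Sigma$ for $t<0$, for some shrinker $\Sigma$, and the convergence is smooth with multiplicity one.

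If $\VV$ is a halfspace, a component of $\Sigma$ that touches $\partial\VV$ at an interior point equals $\partial\VV$ by the strong maximum principle. The other components double to smooth embedded shrinkers \cite[Lem 3.1]{Bao26}. Since any two complete shrinkers in $\RR^{n+1}$ intersect \cite[Cor C.4]{CCMS24}, every $\Sigma$ is connected.

Consider the operator
$$L=\Delta-\tfrac12y\cdot\nabla+|A|^2+\tfrac12$$
on $L^2(\Sigma,e^{-|y|^2/4})$, with Neumann condition. Integration by parts gives
$$\int_\Sigma|y|^2u^2e^{-|y|^2/4}\le\int_\Sigma(4nu^2+16|\nabla u|^2)e^{-|y|^2/4}.$$
Hence $L$ has discrete spectrum, and its eigenfunctions cannot escape to infinity. Let $\Lambda(\Sigma)>\Lambda_2(\Sigma)$ be the two largest eigenvalues, and let $\varphi_\Sigma>0$ be the normalized top eigenfunction. These depend continuously on $\Sigma$ under locally smooth convergence with uniformly bounded geometry.

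If $\Sigma$ is flat, then $\Lambda=1/2$. Otherwise $H\not\equiv0$ and $LH=H$, so $\Lambda\ge1$. In the case of equality $H$ has a sign, and then (the double of) $\Sigma$ is a round cylinder by \cite[Thm 0.17]{CM12}.

\begin{lemma}[uniform instability]\label{lem:unstable}
At a nongeneric Type I point, the infimum of $\Lambda$ over all tangent shrinkers is larger than $1$.
\end{lemma}
\begin{proof}
The tangent shrinkers form the limit set of a precompact curve, so they form a compact connected set. The flat ones are open and closed in it, by continuity of $\Lambda$. So are the cylindrical ones: by \cite[Thm 0.1]{CIM15}, given bounds for entropy and curvature, an embedded shrinker with $H\ge0$ on a sufficiently large ball is a generalized cylinder. Thus at a nongeneric point all tangent shrinkers have $\Lambda>1$, and we conclude by compactness.
\end{proof}

\subsection{Jacobi fields on shrinkers}
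Fix $C_0\ge1$. Let $\Sh$ be the set of oriented shrinkers in $\VV$ with
$$|A|^2\le C_0,\qquad\sep\ge1/C_0,\qquad\Lambda\ge1+1/C_0.$$
This set is compact, so there is a $\kappa\in(0,1)$ with $2(\Lambda-\Lambda_2)\ge\kappa$ on $\Sh$. For $\Sigma\in\Sh$ and $\lambda\in(0,1)$ we define the top coefficient and the expansion factor by
$$\ell_\Sigma(v)=\int_\Sigma v\varphi_\Sigma e^{-|y|^2/4},\qquad E_\Sigma=\lambda^{-2\Lambda(\Sigma)}.$$
Since $\Lambda\le C_0+1/2$, we have
\begin{equation}\label{eq:E}
\lambda^{-\alpha}\le E_\Sigma\le\lambda^{-q},\qquad\text{where }\ \alpha=2+2/C_0,\quad q=2C_0+5.
\end{equation}
Given an integer $k$, for functions on $\Sigma$ or on $\VV$ we use the norm
$$\|v\|=\sup_y\, e^{-|y|}\sum_{i\le k}|\nabla^iv(y)|.$$

\begin{lemma}[growth of Jacobi fields]\label{lem:jacobi}
There is a $C=C(n,C_0,k)$ such that, for any $P$, the following holds if $\lambda$ is small enough. Let $\Sigma\in\Sh$, and let $u$ be a solution of $\partial_tu=\Delta u+|A|^2u$ on $\sqrt{-t}\,\Sigma$, $-1\le t\le-\lambda^2$, with Neumann condition and at most exponential growth. Suppose $u_0=u(\cdot,-1)$ satisfies $|u_0|\le e^{|y|}$, and set $u^+(y)=\lambda^{-1}u(\lambda y,-\lambda^2)$. Then
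$$\ell_\Sigma(u^+)=E_\Sigma\ell_\Sigma(u_0),\qquad\|u^+\|\le CE_\Sigma\big(|\ell_\Sigma(u_0)|+\lambda^\kappa\big).$$
If $u_0$ does not change sign, then also $\|u^+\|\le\lambda^{1-q}|\ell_\Sigma(u_0)|+\lambda^{P+2}$.
\end{lemma}
\begin{proof}
The functions $U_R(y)=R^{-1}u(Ry,-R^2)$ evolve by $L$ in the time variable $-2\log R$. This gives the identity for $\ell_\Sigma$, as well as
\begin{equation}\label{eq:L2}
\|U_R\|_{L^2}\le R^{-2\Lambda}\big(|\ell_\Sigma(u_0)|+CR^\kappa\big)\le E_\Sigma\big(|\ell_\Sigma(u_0)|+C\lambda^\kappa\big)\qquad(\lambda\le R\le1).
\end{equation}
By local derivative estimates at scale $\lambda$, it remains to bound
$$\mathcal U=\lambda^{-1}e^{-|x|/\lambda}|u(x,t)|\qquad\text{for }-2\lambda^2\le t\le-\lambda^2.$$
The function $(-t)^{C_0}|u|$ is a subsolution of the heat equation. Hence Huisken's monotonicity formula on the doubled flow gives, for $4\lambda\le R\le1$,
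\begin{equation}\label{eq:meanvalue}
|u(x,t)|\le C(R/\lambda)^{2C_0}R\int_\Sigma|U_R(y)|\,e^{-|y-x/R|^2/4}.
\end{equation}
If $|x|\ge1/4$, take $R=1$. Since $\Sigma$ has bounded area in unit balls, we obtain $\mathcal U\le C\lambda^{-2C_0-1}e^{|x|-|x|/\lambda}$, which is smaller than any given power of $\lambda$. If $|x|\le1/4$, take $R=4\max\{|x|,\lambda\}$. Then the kernel in \eqref{eq:meanvalue} is at most $e^{|y|-|y|^2/4}$, and $(R/\lambda)^{2C_0+1}\le Ce^{|x|/\lambda}$. So $\mathcal U\le C\|U_R\|_{L^2}$, and \eqref{eq:L2} proves the first estimate.

For the last estimate we need a lower bound for $\varphi_\Sigma$. The Jacobi field $(-t)^{1/2-\Lambda}\varphi_\Sigma(x/\sqrt{-t})$ is a positive supersolution of the heat equation. For $R\ge1$, compare it on $[-R^2,-1]$ with the solution
$$cR^{1-2\Lambda}\Big(1-\frac{|x|^2+2n(t+R^2)}{(4n+2)R^2}\Big).$$
By compactness of $\Sh$, a uniform $c>0$ makes the comparison valid at $t=-R^2$. We infer that $\varphi_\Sigma\ge cR^{1-2\Lambda}/2$ in $B_R$, and thus $\varphi_\Sigma\ge c'e^{-|y|}$. Now let $u_0$ have a sign and $|x|\le1/4$. Use \eqref{eq:meanvalue} with $R=1$, and split the integral at $|y|=|\log\lambda|$. This gives
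$$\mathcal U\le C\lambda^{-2C_0-1}\big(\lambda^{-2}|\ell_\Sigma(u_0)|+e^{-|\log\lambda|^2/8}\big),$$
which implies the assertion for small $\lambda$.
\end{proof}

\section{Linearization near a shrinker}

\subsection{Encoding the flows}\label{sec:encoding}
In the setting of Theorem \ref{thm:sard}, choose a nongeneric Type I point $(x_s,T_s)$ for each parameter $s$ that has one. By Lemmas \ref{lem:embedded} and \ref{lem:unstable}, these parameters form a countable union of sets $Z$ of the following kind, which we call uniform. There are $p$, $Q$, $\VV$ as in Section \ref{sec:coordinates}, a small $\rho>0$ and a constant $C_0$, such that $Q\subset B_\rho(p)$, the ball $B_{4\rho}(p)$ misses $S$ unless $p\in S$, and for all $s\in Z$:
\begin{enumerate}[(1)]
\item $x_s\in Q$ and $T_s\le C_0$;
\item in $B_{4\rho}(p)\times[T_s-\rho^2,T_s)$, the flow $\MM^s$ is a smooth flow $M^s_t$ with $|A|^2\le C_0/(T_s-t)$ and $\sep\ge\sqrt{T_s-t}/C_0$;
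\item all tangent shrinkers at $(x_s,T_s)$ belong to $\Sh$.
\end{enumerate}
We fix a uniform set $Z$ until the end of Section 5. Constants may depend on these data. Each $M^s_t$ is the relative boundary of a region in $\bar\Omega\cap B_{4\rho}(p)$. We choose this region continuously in $t$, which fixes the sign of the distance function.

Fix a small $c_0>0$ and a smooth odd nondecreasing function $\chi$ that is the identity on $[-c_0,c_0]$ and constant on $[2c_0,\infty)$. Fix a cutoff function $\zeta$ that equals $1$ on $B_{\rho/2}$ and is supported in $B_\rho$. Write $g_N=\chi(d_N)$. For $s\in Z$, $x\in Q$, small $r$, and $r^2\le T_s-t\le2r^2$, we encode the rescaled hypersurface by the function
$$G(s,x;t,r)(y)=\zeta(ry)\,g_N(y),\qquad N=r^{-1}\Psi_x^{-1}(M^s_t).$$
If $c_0$ is small enough, this is smooth in $(x,y)$, and
\begin{equation}\label{eq:trivial}
|\partial_x^\beta D_y^iG|\le C_{\beta,i}\,r^{-|\beta|}.
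\end{equation}
Given an integer $K\ge2$, we take $k=K+5$, and regard $G$ as an element of the Banach space $\BB$ of $C^k$ functions on $\VV$ with $\|v\|<\infty$. The functionals $\ell_\Sigma$ are uniformly bounded on $\BB$, and $\Sigma\mapsto g_\Sigma$ is a continuous injection of $\Sh$ into $\BB$.

\begin{lemma}[rough derivative bound]\label{lem:rough}
Let $G=G(s,x;t,r)$ and $G'=G(s',x;t,r)$. Then for every $i$,
$$\|\partial_x(G'-G)\|\le C_i\big(r^{-3/2}\|G'-G\|+r^i\big).$$
\end{lemma}
\begin{proof}
Varying $x$ moves $N$ with velocity $r^{-1}Y(r\,\cdot)$, where $Y$ is a smooth vector field determined by $\Psi$ alone. So in the region where the cutoff equals $1$,
$$\partial_xG=-r^{-1}\chi'(d_N)\,\big(Y(r\,\cdot)\cdot\nu_N\big)\circ\pi_N.$$
It follows that
$$|\partial_x(G'-G)|_{C^k(B_1(y))}\le Cr^{-1}|G'-G|_{C^{k+3}(B_2(y))}.$$
Indeed, if the norm on the right is small, then it controls $N'$ as a graph over $N$, and otherwise we can use \eqref{eq:trivial}. By \eqref{eq:trivial} and interpolation at the length scale $r^{1/6}$, this norm is at most $C_ir^{-1/2}|G'-G|_{C^k(B_2(y))}+C_ir^{i+1}$. In the remaining region $|y|\ge\rho/(2r)-2$, the assertion follows from \eqref{eq:trivial} because of the weight.
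\end{proof}

\subsection{One step of the rescaled flow}
Let $\sigma:[0,1]^m\to Q$ be a $C^K$ map whose derivatives of orders $1,\dots,K$ are bounded by $1$. Let $s\in Z$, and let $t,t^+$ be times with
\begin{equation}\label{eq:times}
1\le\frac{T_s-t}{r^2}\le1+\eps,\qquad 1\le\frac{T_s-t^+}{\lambda^2r^2}\le1+\eps.
\end{equation}
We compare $G(z)=G(s,\sigma(z);t,r)$ with $G^+(z)=G(s,\sigma(z);t^+,\lambda r)$. For a second parameter $s'\ne s$ we define $G'$ and $G'^+$ using the same $\sigma,t,t^+,r$. We write $\partial$ for any first partial derivative in $z$, and set $\iota(r)=\exp(-r^{-1/2})$.

\begin{proposition}[one-step estimates]\label{prop:step}
There is a constant $C_1\ge1$, depending on $K$ but not on $\lambda$, with the following property. Let $P$ be given, let $\lambda$ be small enough, let $\eta>0$, let $\eps\le\eps_0(\lambda,\eta)$, and let $r\le\eps^2$. Suppose that $z_0\in[0,1]^m$ and $\Sigma,\Sigma^+\in\Sh$ satisfy
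\begin{equation}\label{eq:close}
\|G(z_0)-g_\Sigma\|\le\eps,\qquad\|g_{\Sigma^+}-g_\Sigma\|\le\eps.
\end{equation}
Let $v$ and $W$ be one of the following, where everything is evaluated at $z_0$:
\begin{enumerate}[(i)]
\item $v=\partial G$ and $W=\|v\|+r^{1/2}$;
\item $v=\partial^\beta G$ with $1\le|\beta|\le K$, and $W=\eps$, provided that all derivatives of $G$ of orders $1,\dots,K$ have norm at most $\eps$;
\item $v=G'-G$ and $W=\|v\|+\iota(r)$;
\item $v=\partial(G'-G)$ and $W=\|v\|+\eps^{1/2}(\|G'-G\|+\iota(r))$, provided that $\|\partial G\|,\|\partial G'\|\le\eps$.
\end{enumerate}
In (iii) and (iv) we assume \eqref{eq:times} and \eqref{eq:close} for $s'$ as well. Let $v^+$ be the corresponding expression in $G^+$ and $G'^+$. Then
\begin{align}
|\ell_{\Sigma^+}(v^+)-E_\Sigma\ell_\Sigma(v)|&\le\eta W,\label{eq:top}\\
\|v^+\|&\le C_1E_\Sigma\big(|\ell_\Sigma(v)|+\lambda^\kappa W\big).\label{eq:gap}
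\end{align}
In case (iii) we also have
\begin{equation}\label{eq:positive}
\|v^+\|\le\lambda^{-q}|\ell_\Sigma(v)|+\lambda^{P+1}W.
\end{equation}
\end{proposition}

\begin{proof}
Consider the rescaled flows
$$N_\tau(z)=r^{-1}\Psi_{\sigma(z)}^{-1}\big(M^s_{t+(\tau+1)r^2}\big),\qquad-1\le\tau\le\tau^+,$$
where $\tau^+=-\lambda^2+O(\eps)$ corresponds to $t^+$, and define $N'_\tau(z)$ likewise. They have bounded geometry in $B_{\rho/r}$. Put $N=N(z_0)$, $N'=N'(z_0)$ and $R_0=\rho/(4r)$. In Steps 1 and 2, constants may depend on $\lambda$, but not on $\eps$ or $r$, and each use of Lemma \ref{lem:linear} tacitly decreases the radius by a constant.

\medskip

\emph{Step 1: Derivatives of one flow.} For $z$ near $z_0$, write $N(z)$ in $B_{R_0}$ as the normal graph of a function $h(z)$ over $N$. Then $h(z_0)=0$ and
$$\partial_\tau h=\FF(z,y,\tau,h,\nabla h,\nabla^2h),\qquad\partial_1h=0\ \text{ on }\partial N.$$
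The quasilinear operator $\FF$ is uniformly elliptic, with uniformly bounded derivatives, as long as $h$ and $\nabla h$ are small and $\nabla^2h$ is bounded. It depends on $z$ only through $\gamma_{\sigma(z),r}$. So by \eqref{eq:metric}, every derivative of $\FF$ that involves $z$ is $O(re^{|y|})$.

Differentiating, we see that $h_\beta=\partial^\beta h(z_0)$ solves the linearized equation along $N$, with Neumann condition and a source $f_\beta$. Each term of $f_\beta$ is a derivative of $\FF$ times a product of factors $\nabla^ih_{\beta'}$ with $i\le2$ and $1\le|\beta'|<|\beta|$. Either there are at least two factors, and their orders $|\beta'|$ add up to $|\beta|$, or the derivative of $\FF$ involves $z$, and the orders add up to less than $|\beta|$. At $\tau=-1$, the function $h$ is determined by $G(z)(y+h\nu_N)=0$. Thus $h_\beta=-\partial^\beta G|_N$ up to products of at least two $z$-derivatives of $G$ of total order $|\beta|$. Our choice of $k$ allows us to estimate these in $C^3$. On the lateral boundary we simply use $|h_\beta|\le Cr^{-K}\le re^{|y|}$.

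In case (i), Lemma \ref{lem:linear} shows that $w=\partial h(z_0)$ is $O(We^{|y|})$, with source $O(re^{|y|})$. In case (ii), induction on $|\beta|$ shows that $w=h_\beta$ is $O(\eps e^{|\beta||y|})$, with source $O(\eps^2e^{|\beta||y|})$.

\medskip

\emph{Step 2: Differences of two flows.} Let $b=\|G'-G\|+\iota(r)$. Let $\tilde\chi$ be a truncation like $\chi$, of a smaller width suited to the geometry on $[-1,\tau^+]$. The restriction of $\tilde\chi(d_{N'})$ to $N$ satisfies the Neumann condition, since the flows are disjoint. It satisfies \eqref{eq:dist1} everywhere, because this inequality is trivial where the function is not small. It is bounded by $Cbe^{|y|}$ initially, and also on $\partial B_{R_0}$ since $\iota(r)e^{R_0}\ge1$. The barrier from Lemma \ref{lem:linear} therefore bounds it by $Cbe^{|y|}$ at all times. The same holds with $N$ and $N'$ exchanged.

Set $R_1=|\log b|-C'$ with $C'$ large, and note that $R_1<R_0$. By bounded geometry, in $B_{R_1}$ the flow $N'$ is a normal graph over $N$, with small $C^2$ norm and bounded higher derivatives. The orientations agree initially, and hence always. For $z$ near $z_0$, let $h'(z)$ be the graph function of $N'(z)$ over $N$. It solves the same equation as $h(z)$. Subtracting the two equations, we see that $h'(z_0)$ solves a problem \eqref{eq:linear} with $f=0$. Initially it satisfies $h'=-(G'-G)(y+h'\nu_N)$. Lemma \ref{lem:linear} gives
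$$h'(z_0)=O(be^{|y|}).$$
In case (iii) we set $w=h'(z_0)$. This function has no zeros.

In case (iv) we set $w=\partial h'(z_0)-\partial h(z_0)$. By Step 1, applied to both flows, each of the two terms is $O(\eps e^{|y|})$. The coefficients of their equations differ by $O(be^{|y|})$, and their sources differ by $O(rbe^{2|y|})$. So $w$ solves the linearized equation along $N$ with source $O(\eps be^{2|y|})$. Its initial values equal $-v|_N$ up to an error of the same size in $C^3$. On the lateral boundary we have $be^{|y|}\ge c$, and thus $|w|\le C\eps be^{2|y|}$. Since $\eps b\le\eps^{1/2}W$, Lemma \ref{lem:linear} gives $w=O(We^{2|y|})$.

\medskip

\emph{Step 3: Passing to the limit.} In all four cases we have found a function $w=O(We^{K|y|})$ on a ball whose radius tends to infinity as $\eps\to0$. On compact sets, its source is $o(W)$ and its initial values are $-v|_N+o(W)$.

The functions $G^+$ and $G'^+$ near $y$ depend smoothly on the graph functions near $\lambda y$ at time $\tau^+$. Consequently, on compact sets and with all derivatives,
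\begin{equation}\label{eq:extension}
v^+=-\chi'(d_{N^+})\,w^+\circ\pi_{N^+}+o(W),
\end{equation}
where $N^+=\lambda^{-1}N_{\tau^+}$ and $w^+(y)=\lambda^{-1}w(\lambda y,\tau^+)$. Moreover,
\begin{equation}\label{eq:tail}
|D^iv^+(y)|\le C_iWe^{K\lambda|y|}\qquad\text{for all }y\in\VV.
\end{equation}
If $\lambda y$ lies in the ball where $w$ was estimated, \eqref{eq:tail} follows from Steps 1 and 2. Outside of this ball it follows from \eqref{eq:trivial} in cases (i)--(iii). In case (iv) it follows there from case (i), which bounds the derivatives of $\partial G^+$ and $\partial G'^+$ separately by $C\eps e^{\lambda|y|}\le C\eps be^{2\lambda|y|}$. We may assume $K\lambda\le1/2$. Then \eqref{eq:tail} confines $v^+/W$ to a compact subset of $\BB$.

Now suppose that one of the conclusions fails along a sequence with $\eps\to0$. After passing to a subsequence, $\Sigma$ and $\Sigma^+$ converge to the same $\Sigma_\infty\in\Sh$, and $N$ converges to a Euclidean flow of bounded geometry starting from $\Sigma_\infty$. By reflection and the uniqueness of complete flows with bounded curvature \cite{CY07}, this flow is $\sqrt{-\tau}\,\Sigma_\infty$. The functions $-w/W$ converge to a Jacobi field $u$ as in Lemma \ref{lem:jacobi}, where $|u_0|\le e^{|y|}$ because $\|v\|\le W$. In case (iii), $u_0$ does not change sign, since $\Sigma_\infty$ is connected. By \eqref{eq:extension},
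$$\frac{\ell_\Sigma(v)}W\to\ell_{\Sigma_\infty}(u_0),\qquad\frac{v^+}W\to\chi'(d_{\Sigma_\infty})\,u^+\circ\pi_{\Sigma_\infty}\quad\text{in }\BB.$$
The last function restricts to $u^+$ on $\Sigma_\infty$, and has norm at most $C\|u^+\|$ with $C$ independent of $\lambda$. For large $C_1$ and small $\lambda$, this contradicts Lemma \ref{lem:jacobi}.
\end{proof}

\section{Reparametrization}
We use the following result from real algebraic geometry.

\begin{theorem}[algebraic lemma, \cite{Gro87,Bur08,BN21}]\label{thm:algebraic}
Let $Y\subset[0,1]^l$ be a compact semialgebraic set of dimension at most $m$, and let $K\ge1$. Then $Y$ is the union of the images of finitely many maps $[0,1]^m\to Y$ whose derivatives of order at most $K$ are bounded by $1$. The number of maps is bounded in terms of $l$, $m$, $K$, and the number and degrees of the polynomials defining $Y$.
\end{theorem}

The lemma is often stated for open cubes. Applying that version with $K+1$ derivatives gives the one above. The next statement is Yomdin's reparametrization step \cite{Yom87}, in a form for families of maps into a Banach space.

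\begin{lemma}[simultaneous reparametrization]\label{lem:reparam}
Let $K\ge1$, $M\ge1$ and $\vartheta\in(0,1]$. Let $\{F_s\}_{s\in U}$ be $C^K$ maps from $[0,1]^m$ to a Banach space, and let $z_s\in[0,1]^m$. Suppose that for all $s,s'\in U$,
$$\|F_s(z_s)\|\le1,\qquad\sup_z\|F_s-F_{s'}\|\le1,\qquad\sup_z\|\partial^\beta F_s\|\le M\quad(|\beta|=K).$$
Then $U$ can be split into at most $C(m,K,\vartheta)M^{m/K}$ parts, each equipped with a map $\psi:[0,1]^m\to[0,1]^m$, with the following property. For all $s$ in the part, $z_s$ lies in the image of $\psi$, and the derivatives of orders $1,\dots,K$ of $\psi$ and of $F_s\circ\psi$ are bounded by $\vartheta$.
\end{lemma}
\begin{proof}
Divide the cube into $\lceil M^{1/K}\rceil^m$ equal cubes, assign each $s$ to one that contains $z_s$, and rescale. This reduces us to the case $M=1$. In the rest of the proof, $C$ depends only on $m$ and $K$.

Let $\Pi$ be a Taylor polynomial of degree $K-1$ of one of the maps. For every $s$, the difference $F_s-\Pi$ is bounded by $C$, and its derivatives of order $K$ are bounded by $1$. By interpolation, its $C^K$ norm is at most $C$. In particular, $\|\Pi(z_s)\|\le C$. The coefficients of $\Pi$ span a space of dimension at most $C$, which by John's theorem carries a Euclidean norm $|\cdot|$ equivalent to $\|\cdot\|$ up to a factor $C$. Apply Theorem \ref{thm:algebraic} to a rescaling of the set
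$$\{(z,\Pi(z)):\ z\in[0,1]^m,\ |\Pi(z)|^2\le C\}.$$
We obtain at most $C$ maps $\psi$, whose images contain all the $z_s$, such that $\psi$ and $\Pi\circ\psi$ have $C^K$ norm at most $C$. Then so does $F_s\circ\psi=\Pi\circ\psi+(F_s-\Pi)\circ\psi$. A final subdivision into cubes of side at most $\vartheta/C$ proves the lemma.
\end{proof}

\section{The Sard theorem}
By Section \ref{sec:encoding}, Theorem \ref{thm:sard} is equivalent to the following statement.

\begin{theorem*}[Sard theorem for disjoint flows]
Every uniform set $Z$ is a countable union of sets of upper box dimension less than one.
\end{theorem*}

\subsection{Constants and labels}
Recall $\alpha>2$ and $q$ from \eqref{eq:E}. Choose $\delta\in(0,1)$, and then integers $K\ge2$ and $P$, such that
\begin{equation}\label{eq:constants}
2+(2m+1)\delta<(1-\delta)(\alpha-\delta),\qquad\frac{2m(q+1)}{K-1}\le\frac\delta2,\qquad P\delta\ge2q.
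\end{equation}
In this section, $C$ denotes constants that depend only on the data fixed so far. Next choose $\lambda$ small, with $1/\lambda$ an integer, and set
$$\theta=\lambda^{q+1},\qquad\Gamma=2\lambda^{-q},\qquad\eta=\min\{\theta/4,\ \lambda^{P+1}/\Gamma\}.$$
Then choose $\eps\le\eps_0(\lambda,\eta)$ with $\eps^{1/4}\le\lambda\theta$, and put $\eps'=\lambda\theta\eps$. Constants that may depend on these choices and on the following ones are denoted by $C_*$.

Choose a finite set $\Sh_0\subset\Sh$ such that each $g_\Sigma$ is within $\eps'/2$ of some $g_{\Sigma_0}$ with $\Sigma_0\in\Sh_0$, and an integer $J_0\ge1$ with $\#\Sh_0\le2^{J_0}$. Choose $\eps''\in(0,\eps)$ such that $\|g_{a\Sigma}-g_\Sigma\|\le\eps'/4$ for all $\Sigma\in\Sh$ and $1\le a\le\sqrt{1+\eps''}$. All tangent flows at $(x_s,T_s)$ are generated by elements of $\Sh$. Hence for each $s\in Z$ and all sufficiently small $r$ there is a $\Sigma\in\Sh_0$ such that
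\begin{equation}\label{eq:slow}
\|G(s,x_s;t,r')-g_\Sigma\|\le\eps'\quad\text{whenever}\quad\lambda^{J_0}r\le r'\le r,\quad1\le\frac{T_s-t}{r'^2}\le1+\eps''.
\end{equation}
After a further countable decomposition of $Z$, we may assume that this holds for all $s\in Z$ and all $r\le r_0$, where $r_0\le\eps^2$ is independent of $s$. Set $r_j=\lambda^jr_0$. Decreasing $r_0$, we may also assume that $\iota(r_j)\le\eps\lambda^{Pj}$ for all $j\ge0$. We will show that such a set $Z$ has upper box dimension less than one.

Define $t_j(s)$ by rounding $T_s$ down to a multiple of $\eps''r_j^2$ and then subtracting $r_j^2$. Let $\Sigma_j(s)\in\Sh_0$ be a shrinker provided by \eqref{eq:slow} for $r=r_{J_0\lfloor j/J_0\rfloor}$, with the same choice for all $j$ that give the same $r$. Write
$$G_j(s,x)=G(s,x;t_j(s),r_j),\qquad g_j=g_{\Sigma_j},\qquad\ell_j=\ell_{\Sigma_j},\qquad E_j=E_{\Sigma_j}.$$
Then $t_j$ and $t_{j+1}$ satisfy \eqref{eq:times}, and \eqref{eq:slow} gives
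\begin{equation}\label{eq:marked}
\|G_j(s,x_s)-g_j\|\le\eps',\qquad\|g_{j+1}-g_j\|\le2\eps'.
\end{equation}
We say that two parameters agree up to stage $j$ if their labels $(t_i,\Sigma_i)$ coincide for all $i\le j$. There are at most $C_*$ classes at stage $0$. Passing from $j$ to $j+1$ splits each class into at most $\lambda^{-2}$ classes, or at most $2^{J_0}\lambda^{-2}$ classes if $J_0$ divides $j+1$. In particular, a possible drift of the shrinkers only costs a factor $2$ per stage on average.

\subsection{Criticality and separation}
Our first lemma says that the top coefficient is almost critical at the singular point.

\begin{lemma}[criticality]\label{lem:critical}
Let $\sigma$ be as in Proposition \ref{prop:step}, with $\sigma(z_s)=x_s$, and let $v_i$ be a fixed first partial derivative of $G_i(s,\sigma(z))$ at $z_s$. If $\|v_j\|\le\eps$, then $|\ell_j(v_j)|\le\theta\eps$.
\end{lemma}
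\begin{proof}
Set $a_i=|\ell_i(v_i)|$ and $W_i=\|v_i\|+r_i^{1/2}$. If the assertion fails, then $W_j\le2\eps\le2a_j/\theta$. Suppose that $W_i\le2a_i/\theta$ for some $i\ge j$. By \eqref{eq:marked}, case (i) of Proposition \ref{prop:step} applies. It yields $a_{i+1}\ge E_ia_i-\eta W_i\ge E_ia_i/2$, and for small $\lambda$ also
$$W_{i+1}\le C_1E_i(a_i+2\lambda^\kappa W_i)\le C_1(\theta+4\lambda^\kappa)E_ia_i/\theta\le2a_{i+1}/\theta.$$
By induction, $a_i\ge(\lambda^{-2}/2)^{i-j}a_j$ for all $i\ge j$. This contradicts the bound $a_i\le Cr_0^{-1}\lambda^{-i}$ from \eqref{eq:trivial}.
\end{proof}

Next, for $s\ne s'$ that agree up to stage $j$, and for $x\in Q$ and $i\le j$, we set
$$b_i=\|G_i(s',x)-G_i(s,x)\|,\qquad a_i=\big|\ell_i\big(G_i(s',x)-G_i(s,x)\big)\big|.$$
The second lemma says that the top coefficient governs the difference of two flows, up to an error that decays at a very fast rate.

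\begin{lemma}[separation]\label{lem:separation}
Suppose that $G_i(s,x)$ and $G_i(s',x)$ are within $\eps$ of $g_i$ for all $i\le j$. Then
$$b_i\le\Gamma a_i+\lambda^{Pi}\quad(i\le j),\qquad a_{i+1}\ge\tfrac12E_ia_i-\lambda^{Pi}\quad(i<j).$$
\end{lemma}
\begin{proof}
The first inequality holds for $i=0$, since $b_0\le2\eps$. If it holds for some $i<j$, then $W=b_i+\iota(r_i)\le\Gamma a_i+2\lambda^{Pi}$. Case (iii) of Proposition \ref{prop:step} gives
$$a_{i+1}\ge E_ia_i-\eta W,\qquad b_{i+1}\le\tfrac12\Gamma a_i+\lambda^{P+1}W.$$
The former implies the second inequality of the lemma. Together they imply
$$b_{i+1}-\Gamma a_{i+1}\le-\tfrac12\Gamma a_i+2\lambda^{P+1}(\Gamma a_i+2\lambda^{Pi})\le\lambda^{P(i+1)},$$
which closes the induction.
\end{proof}

\subsection{Proof of the Sard theorem}
Fix a large integer $J$, and set
$$j_0=\lceil\delta J\rceil,\qquad\omega=\lambda^{Pj_0},\qquad\omega_j=\lambda^{-q(j-j_0)}\omega.$$
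By \eqref{eq:constants}, we have $\omega\le\omega_j\le\lambda^{qJ}$ for $j_0\le j\le J$. No constant below depends on $J$.

\begin{definition}[cells]
Let $j_0\le j\le J$. A cell of stage $j$ is a pair $(U,\sigma)$, where $U\subset Z$ consists of parameters that agree up to stage $j$, and $\sigma:[0,1]^m\to Q$ is a $C^K$ map with derivatives of orders $1,\dots,K$ bounded by $1$, such that for all $s,s'\in U$ and all $z\in[0,1]^m$:
\begin{enumerate}[(1)]
\item $x_s=\sigma(z_s)$ for some $z_s$;
\item $\|G_i(s,\sigma(z))-g_i\|\le\eps$ for all $i\le j$;
\item $\|\partial_z^\beta G_j(s,\sigma(z))\|\le\eps$ for $1\le|\beta|\le K$;
\item the first partial derivatives of $G_j(s',\sigma(z))-G_j(s,\sigma(z))$ have norm at most $\eps^{1/4}a_j+\omega_j$, where $a_j$ is evaluated at $x=\sigma(z)$.
\end{enumerate}
\end{definition}

By (2), Lemma \ref{lem:separation} applies at every point of the image of $\sigma$. Condition (4) is the Harnack inequality along the cube that was mentioned in the introduction.

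\begin{claim}\label{cla:start}
For large $J$, each class of stage $j_0$ is covered by at most $C_*\lambda^{-2m\delta J}$ cells of stage $j_0$.
\end{claim}
\begin{proof}[Proof of Claim \ref{cla:start}]
Write $r=r_{j_0}$. Divide $Q$ into at most $C_*r^{-2m}$ cubes of side at most $r^2$, parametrize them affinely, and assign each $s$ to a cube that contains $x_s$. Conditions (2) and (3) follow from \eqref{eq:trivial} and \eqref{eq:marked}, since $r\to0$ as $J\to\infty$. By Lemmas \ref{lem:rough} and \ref{lem:separation}, the norms in (4) are at most
$$Cr^{1/2}b_{j_0}+Cr^{P+1}\le Cr^{1/2}(\Gamma a_{j_0}+\omega).$$
So (4) holds for large $J$ as well.
\end{proof}

\begin{claim}\label{cla:step}
Let $J$ be large, and let $(U,\sigma)$ be a cell of stage $j<J$ whose parameters agree up to stage $j+1$. Then $U$ is covered by at most $C\lambda^{-\delta/2}$ cells of stage $j+1$.
\end{claim}
\begin{proof}[Proof of Claim \ref{cla:step}]
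We apply Lemma \ref{lem:reparam} twice, first to group the parameters, and then to construct the new cubes. For $s\in U$ define
$$p_s(z)=\eps^{-1}\ell_j\big(G_j(s,\sigma(z))-g_j\big),\qquad F_s(z)=\eps^{-1}\big(G_{j+1}(s,\sigma(z))-g_{j+1}\big).$$
By (2) and (3), the $C^K$ norm of $p_s$ is at most $C$. Using the maximum norm for gradients, we have
\begin{equation}\label{eq:three}
|p_s(z_s)|\le\theta,\qquad|\nabla p_s(z_s)|\le\theta,\qquad\sup_z|\nabla p_s-\nabla p_{s'}|\le\theta.
\end{equation}
Indeed, the first inequality follows from \eqref{eq:marked}, and the second from (3) and Lemma \ref{lem:critical}. For the third, note that $a_j\le C\eps$ by (2), so that (4) bounds the left hand side by $C\eps^{1/4}+C\eps^{-1}\lambda^{qJ}$.

Apply Lemma \ref{lem:reparam} to the maps $\theta^{-1}\nabla p_s$, with $K-1$ derivatives, $M=C/\theta$ and $\vartheta=1$. This splits $U$ into at most $C\theta^{-m/(K-1)}$ groups. If $s$ and $s'$ are in the same group, then $z_s$ and $z_{s'}$ are joined by a curve of length at most $C$ on which $|\nabla p_s|\le C\theta$. By \eqref{eq:three}, both $p_s$ and $p_{s'}$ are therefore bounded by $C\theta$ at $z_{s'}$, and consequently
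$$\sup_z|p_s-p_{s'}|\le C\theta.$$
In other words, $a_j\le C\theta\eps$ along the whole cube. Now \eqref{eq:positive} gives
$$\sup_z\|F_s-F_{s'}\|\le C\lambda^{-q}\theta+3\lambda^{P+1}\le1.$$
Moreover, $\|F_s(z_s)\|\le\eps'/\eps\le1/2$ by \eqref{eq:marked}. By (3) and case (ii) of Proposition \ref{prop:step}, the derivatives of $F_s$ of order $K$ are bounded by $CE_j\le\theta^{-1}$. We can thus apply Lemma \ref{lem:reparam} to the maps $F_s$ of each group, with $M=\theta^{-1}$ and a small $\vartheta$ independent of $\lambda$. By \eqref{eq:constants}, the total number of parts is at most
$$C\theta^{-m/(K-1)-m/K}\le C\lambda^{-\delta/2}.$$

Equip each part with the map $\sigma\circ\psi$. For small $\vartheta$ its derivatives are bounded by $1$, and $\|F_s\circ\psi\|\le1/2+m\vartheta\le1$. Hence (1), (2) and (3) hold at stage $j+1$. To verify (4), let $D_j$ and $D_{j+1}$ be the largest of the norms appearing in (4) for the old cell at $\psi(z)$ and for the new cell at $z$, respectively. By the chain rule and case (iv) of Proposition \ref{prop:step},
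$$D_{j+1}\le C\vartheta E_j\big(D_j+\eps^{1/2}(b_j+\iota(r_j))\big).$$
Choose $\vartheta$ such that $C\vartheta\le1/4$. Lemma \ref{lem:separation} gives $b_j+\iota(r_j)\le\Gamma a_j+2\omega$ and $E_ja_j/2\le a_{j+1}+\omega$. Since $\eps^{1/4}\Gamma\le1$, we conclude that
$$D_{j+1}\le\tfrac12E_j\big(\eps^{1/4}a_j+\omega_j\big)\le\eps^{1/4}a_{j+1}+\omega+\tfrac12\lambda^{-q}\omega_j\le\eps^{1/4}a_{j+1}+\omega_{j+1}.$$
This proves the claim.
\end{proof}

\begin{claim}\label{cla:diameter}
If $(U,\sigma)$ is a cell of stage $J$, then $\operatorname{diam}U\le C_*\lambda^{(1-\delta)(\alpha-\delta)J}$.
\end{claim}
\begin{proof}[Proof of Claim \ref{cla:diameter}]
Let $s\ne s'$ be in $U$, and apply Lemma \ref{lem:separation} at $x=x_s$. Since $E_i\ge4$, for $j_0\le i<J$ we get $a_{i+1}-\omega\ge\frac12E_i(a_i-\omega)$. As $a_J\le C$ and $E_i/2\ge\lambda^{\delta-\alpha}$, this implies
$$b_{j_0}\le\Gamma a_{j_0}+\omega\le C_*\big(\omega+\lambda^{(\alpha-\delta)(J-j_0)}\big)\le C_*\lambda^{(1-\delta)(\alpha-\delta)J}.$$
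On the other hand, by \eqref{eq:marked}, the hypersurface encoded by $G_{j_0}(s,x_s)$ contains a point $y$ with $|y|\le C$. At this point $G_{j_0}(s,x_s)$ vanishes. The two flows are evaluated at the same time, so \eqref{eq:separated} gives $|G_{j_0}(s',x_s)(y)|\ge\min\{c_0,c|s-s'|\}$. Since $I$ is bounded, it follows that $|s-s'|\le C_*b_{j_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sard}]
Start with the cells from Claim \ref{cla:start}. At each stage, split every cell according to the next label, and then apply Claim \ref{cla:step}. All the splittings by labels, from stage $0$ to stage $J$, contribute a factor of at most $C_*(2\lambda^{-2})^J$. Hence $Z$ is covered by at most
$$C_*(2\lambda^{-2})^J\lambda^{-2m\delta J}(C\lambda^{-\delta/2})^J\le C_*\lambda^{-(2+(2m+1)\delta)J}$$
cells of stage $J$. Here we used that $C$ is independent of $\lambda$, so that $2C\le\lambda^{-\delta/2}$. Since this holds for all large $J$, Claim \ref{cla:diameter} and \eqref{eq:constants} show that the upper box dimension of $Z$ is at most
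$$\frac{2+(2m+1)\delta}{(1-\delta)(\alpha-\delta)}<1,$$
as required.
\end{proof}

\section{Generic initial data}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $Z$ be the set of $s\in I$ for which some flow starting from $M^s$ has a nongeneric Type I point, and choose such a flow $\MM^s$ for each $s\in Z$. We check \eqref{eq:separated}.

If $\Omega=\RR^{n+1}$, the estimate holds initially, and the distance between the supports is nondecreasing by the avoidance principle \cite[Sec 10]{Ilm94}. If $\Omega$ is bounded, let $w$ be the viscosity solution of the level set equation with Neumann condition and initial data $w_0$ \cite{GS93}. By the avoidance principle (\cite[Thm 1.5]{Bao26} for convex domains, and \cite{BH26b} in general), the support of $\MM^s$ lies in the free boundary level set flow of $M^s$, which is the set $\{w=s\}$. By \cite[Thm 1.1]{JKMT22}, for any smooth bounded domain and any $C^2$ initial data satisfying the Neumann condition, $w$ is Lipschitz on $\bar\Omega\times[0,T]$ for each $T$. This gives \eqref{eq:separated}.

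By Theorem \ref{thm:sard}, $Z$ is a countable union of sets of upper box dimension less than one. The closure of each of them has measure zero, and is therefore nowhere dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equiv}]
Assume (b), and let $M$ belong to the open and dense set. By Theorem \ref{thm:generic}, almost every nearby parallel hypersurface of $M$ has only flows whose singular points are flat or cylindrical. Flat points have density one, so they are regular by unit-regularity. This proves (a).

The converse is a combination of known results. Assume (a). By \cite[Thm 1]{DHS26}, there is a dense set of initial data whose flow has only finitely many singularities, all of them spherical or nondegenerate cylindrical. This condition is open. Indeed, such a flow is unique \cite{HW20,BL25}, so the flows from converging initial data converge to it, smoothly away from its singular points \cite{Whi05}. Near these points one uses the stability of spherical singularities \cite{Hui84} and of nondegenerate cylindrical singularities (\cite{SWX25}, see \cite[Sec 2]{DHS26}). Both kinds of singularities are of Type I, by \cite{Hui84} and \cite[Thm 1.9]{SX22}. This proves (b).
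\end{proof}

\begin{thebibliography}{CCMS24}
\small
\bibitem[Bao26]{Bao26} Y. Bao. Some foundational results for free boundary Brakke flows. arXiv:2606.14021.
\bibitem[BH26a]{BH26a} Y. Bao and R. Haslhofer. Free boundary flow through cylindrical singularities. arXiv:2606.17353.
\bibitem[BH26b]{BH26b} Y. Bao and R. Haslhofer. Quantitative avoidance for free boundary flows and applications. arXiv:2609.01026.
\bibitem[BK23]{BK23} R. Bamler and B. Kleiner. On the multiplicity one conjecture for mean curvature flows of surfaces. arXiv:2312.02106.
\bibitem[BL25]{BL25} R. Bamler and Y. Lai. Classification of ancient cylindrical mean curvature flows and the mean convex neighborhood conjecture. arXiv:2512.24524.
\bibitem[BN21]{BN21} G. Binyamini and D. Novikov. The Yomdin-Gromov algebraic lemma revisited. \emph{Arnold Math. J.} 7, 2021.
\bibitem[Buc05]{Buc05} J. Buckland. Mean curvature flow with free boundary on smooth hypersurfaces. \emph{J. Reine Angew. Math.} 586, 2005.
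\bibitem[Bur08]{Bur08} D. Burguet. A proof of Yomdin-Gromov's algebraic lemma. \emph{Israel J. Math.} 168, 2008.
\bibitem[CCMS24]{CCMS24} O. Chodosh, K. Choi, C. Mantoulidis, and F. Schulze. Mean curvature flow with generic initial data. \emph{Invent. Math.} 237, 2024.
\bibitem[CCS23]{CCS23} O. Chodosh, K. Choi, and F. Schulze. Mean curvature flow with generic initial data II. arXiv:2302.08409.
\bibitem[CIM15]{CIM15} T. Colding, T. Ilmanen, and W. Minicozzi. Rigidity of generic singularities of mean curvature flow. \emph{Publ. Math. IH\'ES} 121, 2015.
\bibitem[CM12]{CM12} T. Colding and W. Minicozzi. Generic mean curvature flow I; generic singularities. \emph{Ann. of Math.} 175, 2012.
\bibitem[CMS25]{CMS25} O. Chodosh, C. Mantoulidis, and F. Schulze. Mean curvature flow with generic low-entropy initial data II. \emph{Duke Math. J.}, 2025. arXiv:2309.03856.
\bibitem[CY07]{CY07} B.-L. Chen and L. Yin. Uniqueness and pseudolocality theorems of the mean curvature flow. \emph{Comm. Anal. Geom.} 15, 2007.
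\bibitem[DHS26]{DHS26} J. Daniels-Holgate, O. Hershkovits, and G. Sz\'ekelyhidi. Generic mean curvature flow has finitely many singularities. arXiv:2610.12763.
\bibitem[Ede20]{Ede20} N. Edelen. The free-boundary Brakke flow. \emph{J. Reine Angew. Math.} 758, 2020.
\bibitem[FRS20]{FRS20} A. Figalli, X. Ros-Oton, and J. Serra. Generic regularity of free boundaries for the obstacle problem. \emph{Publ. Math. IH\'ES} 132, 2020.
\bibitem[Gro87]{Gro87} M. Gromov. Entropy, homology and semialgebraic geometry. \emph{Ast\'erisque} 145--146, 1987.
\bibitem[GS93]{GS93} Y. Giga and M.-H. Sato. Neumann problem for singular degenerate parabolic equations. \emph{Differential Integral Equations} 6, 1993.
\bibitem[Hui84]{Hui84} G. Huisken. Flow by mean curvature of convex surfaces into spheres. \emph{J. Differential Geom.} 20, 1984.
\bibitem[Hui90]{Hui90} G. Huisken. Asymptotic behavior for singularities of the mean curvature flow. \emph{J. Differential Geom.} 31, 1990.
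\bibitem[HW20]{HW20} O. Hershkovits and B. White. Nonfattening of mean curvature flow at singularities of mean convex type. \emph{Comm. Pure Appl. Math.} 73, 2020.
\bibitem[Ilm94]{Ilm94} T. Ilmanen. Elliptic regularization and partial regularity for motion by mean curvature. \emph{Mem. Amer. Math. Soc.} 108, 1994.
\bibitem[Ilm03]{Ilm03} T. Ilmanen. Problems in mean curvature flow. Problem list, 2003.
\bibitem[JKMT22]{JKMT22} J. Jang, D. Kwon, H. Mitake, and H. V. Tran. Level-set forced mean curvature flow with the Neumann boundary condition. \emph{J. Math. Pures Appl.} 168, 2022.
\bibitem[Sta96]{Sta96} A. Stahl. Regularity estimates for solutions to the mean curvature flow with a Neumann boundary condition. \emph{Calc. Var. Partial Differential Equations} 4, 1996.
\bibitem[SWX25]{SWX25} A. Sun, Z. Wang, and J. Xue. Passing through nondegenerate singularities in mean curvature flows. arXiv:2501.16678.
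\bibitem[SX22]{SX22} A. Sun and J. Xue. Generic mean curvature flows with cylindrical singularities I: the normal forms and nondegeneracy. arXiv:2210.00419.
\bibitem[Sz\'e26]{Sze26} G. Sz\'ekelyhidi. Nondegenerate neck pinches along the mean curvature flow. arXiv:2603.11022.
\bibitem[Whi05]{Whi05} B. White. A local regularity theorem for mean curvature flow. \emph{Ann. of Math.} 161, 2005.
\bibitem[Whi35]{Whi35} H. Whitney. A function not constant on a connected set of critical points. \emph{Duke Math. J.} 1, 1935.
\bibitem[Yom83]{Yom83} Y. Yomdin. The geometry of critical and near-critical values of differentiable mappings. \emph{Math. Ann.} 264, 1983.
\bibitem[Yom87]{Yom87} Y. Yomdin. Volume growth and entropy. \emph{Israel J. Math.} 57, 1987.
\end{thebibliography}
\end{document}
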